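\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[parfill]{parskip}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=green!40!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Open Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title{LDCs of length $\exp((\log k)^{3/2+\eps})$ with $O(\log\log k)$ queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A {\em $q$-query locally decodable code} (LDC) encodes $k$ bits into $n$ bits so that any one message bit can be recovered from $q$ positions of a corrupted codeword. Reed--Muller codes need about $\log k/\log\log k$ queries to reach quasipolynomial length. With far fewer queries, the shortest published codes have length $\exp(\exp(O((\log\log k)^2)))$.

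We construct binary linear LDCs with $O(\log\log k)$ queries and length $\exp((\log k)^{3/2+\eps})$, for every fixed $\eps>0$. Each query is uniformly distributed in its own block, and the decoder outputs the xor of the bits it reads. A constant fraction of errors can be tolerated with a further factor of $O(\log\log\log k)$ in the number of queries. We also obtain private information retrieval with one-bit answers and total communication $(\log k)^{3/2}(\log\log k)^{O(1)}$. To our knowledge, no earlier protocol, with any number of servers, was polynomially below $\log^2 k$. The construction alternates two steps: list decoding lowers the degree of a polynomial, and interpolation lowers its number of variables.
\end{abstract}

\section{Introduction}

A {\em $q$-query locally decodable code (LDC)} allows any bit of a $k$-bit message to be recovered, with good probability, by reading $q$ positions of a corrupted $n$-bit codeword. Katz and Trevisan \cite{KT00} introduced these codes and related them to private information retrieval (PIR) \cite{CGKS98}. There, a client reads one bit of a database held by $q$ servers, and no single server learns which bit. The main problem in the area is the following.

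\begin{question}\label{q:main}
How short can a binary LDC be when the number of queries is constant, or grows very slowly with $k$?
\end{question}

For $q=2$ the length is exponential \cite{KdW04}. For $q=3$, nearly quadratic lower bounds were proved in \cite{KdW04,Woo07}. Bhattacharyya, Chandran and Ghoshal \cite{BCG19} gave a combinatorial proof of such a bound for {\em strong} codes, in which each decoding triple gives the correct xor for every message. The best published bound is now $\tilde\Omega(k^3)$ for three queries \cite{AGKM23}, and $\tilde\Omega(k^{q/(q-2)})$ for every constant $q\ge3$ \cite{KdW04,BHKL24,JM24}.

The constructions are much longer. Reed--Muller codes have quasipolynomial length only when $q=\Omega(\log k/\log\log k)$. Matching vector codes \cite{Yek08,Efr12,DGY11,GR26} achieve length $\exp(\exp((\log k)^{c}))$, for any constant $c>0$, with a constant number of queries. Very recently, Ball, Podolskii and Prior \cite{BPP26} constructed $3$-query binary codes of length $\exp(\exp(O((\log\log k)^2)))$. They ask whether more queries can be used to improve their bound.

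One way to compare codes with different numbers of queries is the product $q\log n$. It is the total communication of the associated PIR protocol, and it is at least $\log k$. Chor, Goldreich, Kushilevitz and Sudan \cite{CGKS98} achieved communication $O(\log^2k\,\log\log k)$ with $O(\log k)$ servers. As far as we know, the exponent $2$ has not been lowered since, for any number of servers. We lower it to $3/2$, with exponentially fewer servers. Our codes have the following form.

\begin{definition}\label{def:ldc}
A linear code $\cC:\F_2^k\to\F_2^n$ is a {\em smooth strong $q$-query LDC} if its positions are divided into $q$ blocks of equal size and, for every $i\in[k]$, there is a random tuple of positions $(p_1,\dots,p_q)$ such that:
\begin{itemize}
\item[(i)] each $p_j$ is uniformly distributed in the $j$th block, and
\item[(ii)] $f_i=\cC(f)_{p_1}+\dots+\cC(f)_{p_q}$ for every message $f\in\F_2^k$ and every outcome of the tuple.
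\end{itemize}
\end{definition}

If a $\delta$ fraction of the codeword is corrupted, this decoder errs with probability at most $q\delta$. By (i), a maximal family of disjoint decoding tuples for $i$ has at least $n/q^2$ members. So these codes are a $q$-query version of the strong codes of \cite{BCG19}, without the technical condition imposed there on intersections between tuples. Our main result is the following.

\begin{theorem}\label{thm:main}
For all sufficiently large $k$ and every integer $a$ with $4\le a\le\log k$, there is a smooth strong $q$-query LDC $\cC:\F_2^k\to\F_2^n$ with
\[
q=O\!\left(\frac{(\log\log k)^2}{\log a}\right)
\qquad\text{and}\qquad
\log n=O\!\left(a^5(\log k)^{3/2}(\log\log k)^6\right).
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Fix $\eps\in(0,1]$.
\begin{itemize}
\item[(i)] There are smooth strong LDCs with $O(\eps^{-1}\log\log k)$ queries and length $\exp(O((\log k)^{3/2+\eps}))$.
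\item[(ii)] There are binary linear LDCs of length $\exp(O((\log k)^{3/2+\eps}))$ that tolerate a $1/12$ fraction of errors, with success probability $2/3$, using $O_\eps(\log\log k\cdot\log\log\log k)$ queries.
\item[(iii)] There is a perfectly private and perfectly correct one-round PIR protocol for $k$-bit databases with $O((\log\log k)^2)$ servers, one-bit answers, and total communication $(\log k)^{3/2}(\log\log k)^{O(1)}$.
\end{itemize}
\end{corollary}

These results do not settle Open Question~\ref{q:main}. The number of queries is unbounded, the length is superpolynomial, and neither of the known bounds for $q=3$ is improved.

\subsection{Proof Overview}

View the message as a function $f$ on a vector space $X$. We must recover $f(x)$ as a sum of $q$ table entries, each at a uniformly random position. If $f$ is a polynomial of degree $\Delta$, then $\Delta+1$ points on a random line through $x$ suffice. So we try to lower the degree.

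We start from an idea of Ball, Podolskii and Prior \cite{BPP26}. Write $x=u+\alpha$ with $\alpha$ uniform. Let $v$ be a list of products of functions of $u$ with bits of $\alpha$, masked by a uniform pad $\beta$. They find identities of the form
\[
f(x)=\Phi(u,v)+R_{\alpha,\beta}(u),\tag{$\star$}
\]
where the remainder $R_{\alpha,\beta}$ has lower degree than $f$. The pair $(u,v)$ is uniform, so $\Phi$ can be stored as a table. They continue with the same table, and each step {\em multiplies} the length of the pad by a power of $\log k$. We instead encode $R_{\alpha,\beta}$ as a new message, separately for each $(\alpha,\beta)$, in the spirit of the recursion of Ambainis \cite{Amb97}. A step then costs a constant number of queries and {\em adds} the length of $(\alpha,\beta)$ to $\log n$. The products of all bits of $u$ with all bits of $\alpha$ already number $\log^2k$, so the task is to use fewer products.

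To see where ($\star$) comes from, let $z$ be a coordinate of $u$, let $\gamma_1,\gamma_2$ be bits of $\alpha$, and put $v_i=\beta_i+z\gamma_i$. Then $v_1v_2$ equals $z^2\gamma_1\gamma_2$ up to an error that is linear in $z$. Claim~\ref{cl:local} extends this to $z^e$ times any function of a short string of bits.

With $s$ variables, we want almost all of them to lose degree at once, without pairing every variable with every bit of $\alpha$. We encode $u$ and $\alpha$ with the same Reed--Solomon code and multiply only symbols in the same location. A low-degree error at a location then behaves like a corrupted symbol in the encoding of $\alpha$. List decoding cancels the error terms in which many locations are uncorrupted, and the surviving terms have low degree. This takes the place of the flat polynomials and the correlation lemma of \cite{BPP26}. The list decoder needs a little advice about $\alpha$, which costs one more query. For constant $a$, the number of products is about $s$ rather than $s^2$.

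This step works only while the degree exceeds the number of variables. So we must also reduce the number of variables. Here we borrow an idea from Kedlaya and Umans \cite{KU11}: a low-degree polynomial over a large field can be evaluated from several evaluations over a smaller one. The point $x$ will be a univariate polynomial of degree less than $D\approx\log k$, split into $s$ polynomials of degree less than $d=D/s$. The current function is a sum, over about $D$ {\em probes} $t$, of functions of the $s$ values at $t$. We merge these values in threes, as elements of a cubic extension field. This leaves $s/3$ variables of very large degree. We lower the degree using ($\star$), and then interpolation takes us back to the small field and to the {\em same} set of probes. After $\log_3D$ rounds, one variable is left.

Every probe needs its own products, and we count them in two ways. Ignoring powers of $a$ and logarithmic factors, about $D$ probes need $s$ products each, which gives $Ds$. On the other hand, the products at one location are bilinear in two polynomials with about $d$ coefficients each, whatever the probe. So they span a space of dimension about $sd^2=Dd$. Since $sd=D$, one of the two counts is at most $D^{3/2}$.

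The worst case is $s\approx d\approx\sqrt D$. A better count in this range would lower the exponent $3/2$, but we do not know how to obtain one.

\section{Preliminaries}

Logarithms are to base $2$. All fields have characteristic $2$. We fix an $\F_2$-basis in each field, so that its elements are also bit strings.

Fix $k$ and $a$ as in Theorem~\ref{thm:main}. Let $D$ be the least power of $3$ with $D\ge\log k$. Let $m$ be the least positive even integer with $2^m\ge20a^3mD$, and put $\mu=3m$. Then $\log a\le m=O(\log\log k)$. Let
\[
F=\F_{2^m},\qquad E=\F_{2^\mu}\supset F,\qquad X=\{x\in F[Y]:\deg x<D\}.
\]
We identify $X$ with $\F_2^{mD}$. Note that $|X|\ge k$.

\begin{definition}\label{def:dec}
A set $\mathcal F$ of functions $X\to E$ is {\em $(q,\ell)$-decodable} if there is a randomized map from $x\in X$ to tuples $(p_1,\dots,p_q)$ of strings in $\F_2^\ell$ such that:
\begin{itemize}
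\item[(i)] for every $x$, each $p_j$ is uniformly distributed, and
\item[(ii)] for every $f\in\mathcal F$ there are tables $T_1,\dots,T_q:\F_2^\ell\to E$ with $f(x)=\sum_jT_j(p_j)$ for every $x$ and every outcome.
\end{itemize}
\end{definition}

The randomized map does not depend on $f$. We may use strings shorter than $\ell$, since they can be extended by random bits that the tables ignore.

\begin{claim}\label{cl:code}
If the set of all functions $X\to E$ is $(q,\ell)$-decodable, then there is a smooth strong $q$-query LDC of dimension $k$ and length $q2^\ell$.
\end{claim}

\begin{proof}
Choose distinct $x_1,\dots,x_k\in X$, and let $T^i_1,\dots,T^i_q$ be tables for the indicator function of $x_i$. Let $\pi_0:E\to\F_2$ be $\F_2$-linear with $\pi_0(1)=1$. Encode $f\in\F_2^k$ by placing $\sum_if_i\,\pi_0(T^i_j(p))$ at position $p$ of block $j$. This encoding is linear. The bits at the positions generated from $x_i$ sum to $f_i$.
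\end{proof}

\paragraph*{Probes.}
Since $m$ is even, $3$ divides $2^m-1$. Thus $F$ has $2(2^m-1)/3\ge12a^3mD$ elements that are not cubes. Fix a set $\Omega$ of non-cubes with
\[
|\Omega|=4a^3\mu D.
\]
For $t\in\Omega$ the polynomial $Z^3-t$ is irreducible over $F$. Fix a root $\theta_t\in E$. Then $1,\theta_t,\theta_t^2$ is a basis of $E$ over $F$.

Let $s\le D$ be a power of $3$. Every $x\in X$ has a unique expansion
\[
x(Y)=\sum_{i=0}^{s-1}Y^i\,x_{s,i}(Y^s),\qquad x_{s,i}\in F[Z],\quad\deg x_{s,i}<D/s.
\]
For $\theta\in E$, put $x[s,\theta]=(x_{s,0}(\theta),\dots,x_{s,s-1}(\theta))\in E^s$. This vector is $F$-linear in $x$, and it lies in $F^s$ when $\theta\in F$. We use two families of $E$-vector spaces of functions on $X$:
\begin{align*}
\cA_s&=\operatorname{span}\{\,x\mapsto g(x[s,t]) \;:\; t\in\Omega,\ g:F^s\to E\text{ arbitrary}\,\},\\
\cP_{s,\Delta}&=\operatorname{span}\{\,x\mapsto g(x[s,\theta_t]) \;:\; t\in\Omega,\ g\text{ a polynomial over $E$ of total degree}\le\Delta\,\}.
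\end{align*}
Here $\Delta$ is a positive real number. These spaces are invariant under translations of $X$. Since $x[D,t]$ is the coefficient vector of $x$, the space $\cA_D$ contains all functions $X\to E$.

\begin{claim}\label{cl:spaces}
Let $s<D$ be a power of $3$. Then:
\begin{itemize}
\item[(i)] $\cA_{3s}\subseteq\cP_{s,\,s2^\mu}$, and
\item[(ii)] $\cP_{s,\Delta}\subseteq\cA_s$ whenever $\Delta\le4a^3\mu s$.
\end{itemize}
\end{claim}

\begin{proof}
Comparing the expansions for $s$ and $3s$ gives $x_{s,i}(Z)=\sum_{j=0}^2Z^jx_{3s,i+js}(Z^3)$. Hence
\[
x_{s,i}(\theta_t)=\sum_{j=0}^2\theta_t^j\,x_{3s,i+js}(t).
\]
The values $x_{3s,i+js}(t)$ lie in $F$, so $x[s,\theta_t]$ determines $x[3s,t]$. Every function $E^s\to E$ is a polynomial of total degree less than $s|E|$. This proves (i).

For (ii), let $\deg g\le\Delta$. The univariate polynomial $g(x_{s,0}(Z),\dots,x_{s,s-1}(Z))$ has degree at most $\Delta(D/s-1)<|\Omega|$. By Lagrange interpolation, its value at $\theta_t$ is a linear combination of its values at the points of $\Omega$, with coefficients that do not depend on $x$. Its value at $t'\in\Omega$ is $g(x[s,t'])$.
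\end{proof}

\begin{claim}\label{cl:base}
The space $\cA_1$ is $(m+1,\mu mD)$-decodable.
\end{claim}

\begin{proof}
The $m$ bits of $x[1,t]=x(t)$ are $\F_2$-linear in the bits of $x$. So every $f\in\cA_1$ agrees on $\F_2^{mD}$ with a polynomial $\tilde f$ over $E$ of degree at most $m$. Fix distinct nonzero $c_0,\dots,c_m\in E$ and choose $\eta\in E^{mD}$ uniformly. Each point $x+c_j\eta$ is uniform. By interpolation on this line, $f(x)$ is a fixed linear combination of the values $\tilde f(x+c_j\eta)$.
\end{proof}

\paragraph*{Locations.}
Let $s\le D$ and put $M=2a^2s$. Since $M\le|F|$, we can fix a set $B\subseteq F$ of $M$ {\em locations}. For $b\in B$, define the linear form
\[
\lambda_b(w)=w_0+bw_1+\dots+b^{s-1}w_{s-1},\qquad w\in E^s.
\]
Any $s$ of these forms are linearly independent. The next claim spreads the degree of a monomial over almost all locations.

\begin{claim}\label{cl:spread}
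Let $r\ge1$ and $\delta>Mr$ be integers. Every monomial of degree $\delta$ in $s$ variables is a sum of polynomials $G\cdot\prod_{b\in S}\lambda_b^{\,r}$, where $S\subseteq B$, $|S|=M-s+1$, and $\deg G\le\delta-|S|r$.
\end{claim}

\begin{proof}
The monomial is a linear combination of products $\prod_b\lambda_b^{r_b}$ with $\sum_br_b=\delta$. A product with at least $M-s+1$ exponents $r_b\ge r$ has the required form. In any other product, there are $s$ forms with exponents less than $r$, and they form a basis. Also, some exponent $r_{b_0}$ exceeds $r$, because $\delta>Mr$. Rewrite one factor $\lambda_{b_0}$ in that basis. In each resulting product, $\sum_b\min(r_b,r)$ has increased by one. This quantity is at most $Mr$, so the process ends.
\end{proof}

For $S\subseteq B$ and $y\in E^S$, define the {\em list}
\[
\mathcal L(y)=\{w\in E^s:\lambda_b(w)=y_b\text{ for at least $2as$ locations }b\in S\}.
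\]
We need the following standard form of the Johnson bound.

\begin{claim}\label{cl:list}
$|\mathcal L(y)|<2a$.
\end{claim}

\begin{proof}
Suppose that $\mathcal L(y)$ has $2a$ distinct members. For each of them, take the set of locations where it agrees with $y$. Two of these sets share at most $s-1$ locations. So their union has size at least $2a\cdot2as-\binom{2a}{2}(s-1)>2a^2s=|B|$, which is impossible.
\end{proof}

\paragraph*{Masked powers.}
The last tool describes what can be computed at a single location. The point is that $H_y$ below depends only on $z$ and the masked values, while the coefficients of $r_y$ do not depend on $z$.

\begin{claim}\label{cl:local}
Let $e\ge1$. For $z\in E$, $\gamma\in\F_2^\mu$ and $\beta\in E^{\mu\times e}$, put
\[
v_{i,j}=\beta_{i,j}+z^j\gamma_i\qquad(i\in[\mu],\ j\in[e]).
\]
For each $y\in\F_2^\mu$ there are a function $H_y(z,v)$ and a polynomial $r_y\in E[Z]$ of degree less than $\mu$, with coefficients depending only on $(\gamma,\beta)$, such that
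\[
H_y(z,v)=z^e\,\mathbf 1[\gamma=y]+r_y(z)
\qquad\text{and}\qquad
\sum_yr_y=0.
\]
\end{claim}

\begin{proof}
We first treat monomials $\gamma^I=\prod_{i\in I}\gamma_i$ in place of indicators. Let $I\subseteq[\mu]$ be nonempty, and introduce variables $\zeta_i$ for $i\in I$. Let $Q_I(Z;\zeta)$ be the remainder of $Z^e$ on division by $\prod_{i\in I}(Z-\zeta_i)$. It has degree less than $|I|$ in $Z$ and degree at most $e$ in each $\zeta_i$. Moreover,
\begin{equation}\label{eq:diag}
Q_I(z;\zeta)=z^e\quad\text{as soon as some $\zeta_i$ is set to $z$.}
\end{equation}
Define linear functionals $\Lambda_i,\Lambda_i'$ on the polynomials of degree at most $e$ in $\zeta_i$ by
\[
\Lambda_i(1)=\gamma_i,\quad\Lambda_i(\zeta_i^j)=\beta_{i,j},
\qquad
\Lambda_i'(1)=0,\quad\Lambda_i'(\zeta_i^j)=v_{i,j}\qquad(j\in[e]).
\]
Then $\Lambda'_i=\Lambda_i+\gamma_i\,\mathrm{ev}_z$, where $\mathrm{ev}_z$ is evaluation at $z$. Put
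\[
H_I=\Big(\bigotimes_{i\in I}\Lambda_i'\Big)Q_I(z;\cdot),
\qquad
r_I(Z)=\Big(\bigotimes_{i\in I}\Lambda_i\Big)Q_I(Z;\cdot).
\]
The value $H_I$ depends only on $(z,v)$. The polynomial $r_I$ has degree less than $\mu$ and depends only on $(\gamma,\beta)$.

Expand $\bigotimes_i(\Lambda_i+\gamma_i\,\mathrm{ev}_z)$ into $2^{|I|}$ terms. The term with no evaluation contributes $r_I(z)$ to $H_I$. By \eqref{eq:diag} and $\Lambda_i(1)=\gamma_i$, every other term contributes $z^e\gamma^I$. There is an odd number of these terms, so $H_I=z^e\gamma^I+r_I(z)$. The same identity holds for $I=\emptyset$ with $H_\emptyset=z^e$ and $r_\emptyset=0$.

Now write $\mathbf 1[\gamma=y]=\sum_Ic_{y,I}\gamma^I$ with $c_{y,I}\in\F_2$. Take $H_y=\sum_Ic_{y,I}H_I$ and $r_y=\sum_Ic_{y,I}r_I$. The indicators sum to $1$, so $\sum_yc_{y,I}=0$ for all $I\ne\emptyset$. Hence $\sum_yr_y=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

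We first prove our version of ($\star$).

\begin{claim}\label{cl:step}
Let $s<D$ be a power of $3$, and let $\Delta\ge4a^3\mu s$. There are maps $\varphi:X\times X\to\F_2^W$ and $\psi:X\to\F_2^{W'}$, with
\[
W\le32a^5\mu^4D^{3/2}\qquad\text{and}\qquad W'=4a^2\mu D,
\]
that have the following property. For every $f\in\cP_{s,\Delta}$ there are a function $\Phi:X\times\F_2^W\times\F_2^{W'}\to E$, additive in its last argument, and functions $R_{\alpha,\beta}\in\cP_{s,2\Delta/a}$, such that
\begin{equation}\label{eq:step}
f(u+\alpha)=\Phi\big(u,\ \beta+\varphi(u,\alpha),\ \psi(\alpha)\big)+R_{\alpha,\beta}(u)
\end{equation}
for all $u,\alpha\in X$ and $\beta\in\F_2^W$.
\end{claim}

\begin{proof}
Put $d=D/s$ and $J=4a\mu$. Let $M=2a^2s$, $B$ and $\lambda_b$ be as in the previous section.

\paragraph*{The products.}
For $x\in X$ and $b\in B$, let $x^{(b)}=\sum_{i<s}b^ix_{s,i}\in F[Z]$. This polynomial has degree less than $d$, and $x^{(b)}(\theta_t)=\lambda_b(x[s,\theta_t])$. Put
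\[
U_{t,b}=u^{(b)}(\theta_t),\qquad\Gamma_{t,b}=\alpha^{(b)}(\theta_t),
\]
and let $\Gamma_{t,b,i}\in\F_2$ be the $i$th bit of $\Gamma_{t,b}$. We need the products
\begin{equation}\label{eq:products}
U_{t,b}^{\,j}\,\Gamma_{t,b,i}\in E\qquad(t\in\Omega,\ b\in B,\ i\in[\mu],\ j\in[J]).
\end{equation}
Each bit of each product is a function $X\times X\to\F_2$ of $(u,\alpha)$. Let $W$ be the dimension of the $\F_2$-span of these functions, and let the coordinates of $\varphi$ be a basis of this span.

Counting the bits in \eqref{eq:products} gives
\[
W\le|\Omega|\cdot M\cdot\mu\cdot J\cdot\mu=32a^6\mu^4Ds.
\]
For a second bound, fix $b$ and $j$. For every $t$, the bits of $U_{t,b}^j$ are $\F_2$-linear in the at most $Jdm$ coefficient bits of $(u^{(b)})^j$. The bits of $\Gamma_{t,b}$ are $\F_2$-linear in the $dm$ coefficient bits of $\alpha^{(b)}$. So, for all $t$ and $i$, the bits of \eqref{eq:products} lie in the span of the pairwise products of these coefficient bits. Therefore
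\[
W\le M\cdot J\cdot Jdm\cdot dm\le32a^4\mu^4Dd.
\]
The geometric mean of the two bounds is $32a^5\mu^4D^{3/2}$.

By the choice of $\varphi$, there are $\F_2$-linear maps $\Pi_{t,b,i,j}:\F_2^W\to E$ that send $\varphi(u,\alpha)$ to the products \eqref{eq:products}. Write $v=\beta+\varphi(u,\alpha)$. If $\sigma$ is a power of $2$, then raising to the power $\sigma$ is additive and fixes $\F_2$. Hence
\begin{equation}\label{eq:words}
\Pi_{t,b,i,j}(v)^\sigma=\Pi_{t,b,i,j}(\beta)^\sigma+(U_{t,b}^{\sigma})^j\,\Gamma_{t,b,i}.
\end{equation}

\paragraph*{The advice.}
Let $K$ be an extension of $E$ of degree $s$, with basis $\omega_0,\dots,\omega_{s-1}$. We use this basis to identify $E^s$ with $K$. Put $\alpha^\sharp=\sum_i\omega_i\alpha_{s,i}\in K[Z]$, so that $\alpha^\sharp(\theta_t)=\alpha[s,\theta_t]$. Let $\psi(\alpha)$ be the list of polynomials $(\alpha^\sharp)^j$ for $0\le j<2a$. Each is described by $2ad$ coefficients in $K$, so $\psi(\alpha)$ has $4a^2d\cdot\mu s=W'$ bits. Also fix an $E$-linear map $\pi:K\to E$ with $\pi(1)=1$.

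\paragraph*{Splitting into terms.}
The maps $\varphi$ and $\psi$ do not depend on $f$, and identities of the form \eqref{eq:step} can be added. Expanding $f(u+\alpha)$, it suffices to find such an identity for a single term $N(\bar u)\,h(w)$. Here
\[
\bar u=u[s,\theta_t],\qquad w=\alpha[s,\theta_t]
\]
for some $t\in\Omega$, $N$ is a monomial of degree $\delta\le\Delta$, and $h:E^s\to E$ is a function. If $\delta\le2\Delta/a$, we put the whole term in $R_{\alpha,\beta}$. So assume that $\delta>2\Delta/a$.

Since $\Delta\ge4a^3\mu s=2aM\mu$, there is a power of two $\sigma\ge1$ with
\begin{equation}\label{eq:sigma}
\frac{\Delta}{4aM\mu}<\sigma\le\frac{\Delta}{2aM\mu}.
\end{equation}
Let $e=\lfloor(\delta-1)/(M\sigma)\rfloor$, so that $M\sigma e<\delta\le M\sigma(e+1)$. By \eqref{eq:sigma}, we have $\delta>M\sigma$ and $\Delta/(M\sigma)<J$. Thus $1\le e\le J$. Write $z_b=U_{t,b}^\sigma=\lambda_b(\bar u)^\sigma$. By Claim~\ref{cl:spread} with $r=\sigma e$, it suffices to treat a term
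\begin{equation}\label{eq:term}
G(\bar u)\,h(w)\prod_{b\in S}z_b^e,
\qquad\text{where }|S|=M-s+1\text{ and }\deg G\le M\sigma+s\sigma e.
\end{equation}

\paragraph*{List decoding.}
For each $b\in S$, apply Claim~\ref{cl:local} to the masked values \eqref{eq:words}, with $z=z_b$ and $\gamma=\Gamma_{t,b}$. For each $c\in E$, this gives a value $H_{b,c}$ that depends only on $(u,v)$, and a polynomial $r_{b,c}$ of degree less than $\mu$ that depends only on $(\alpha,\beta)$. They satisfy
\begin{equation}\label{eq:H}
H_{b,c}=z_b^e\,\mathbf 1[\lambda_b(w)=c]+r_{b,c}(z_b),\qquad\sum_{c\in E}r_{b,c}=0.
\end{equation}
For each $y\in E^S$, Claim~\ref{cl:list} lets us fix a polynomial $P_y\in K[Z]$ of degree less than $2a$ such that $P_y(w')=h(w')$ for all $w'\in\mathcal L(y)$. It does not depend on $u$, $\alpha$ or $\beta$. Define
\[
\Psi=G(\bar u)\sum_{y\in E^S}P_y(w)\prod_{b\in S}H_{b,y_b}\ \in K.
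\]
We can write $\Psi=\sum_{j<2a}c_j(u,v)\,w^j$ with $c_j(u,v)\in K$. Read $\eta\in\F_2^{W'}$ as a list of polynomials $\eta_j\in K[Z]$, and set
\[
\Phi(u,v,\eta)=\pi\Big(\sum_{j<2a}c_j(u,v)\,\eta_j(\theta_t)\Big).
\]
This is additive in $\eta$, and $\Phi(u,v,\psi(\alpha))=\pi(\Psi)$.

Now expand the product in $\Psi$ using \eqref{eq:H}. Let $S'$ denote the set of locations at which the first summand is chosen. Then $\Psi=\sum_{S'\subseteq S}\Psi_{S'}$, where
\[
\Psi_{S'}=G(\bar u)\prod_{b\in S'}z_b^e
\sum_{\substack{y\in E^S\\ y_b=\lambda_b(w)\text{ for }b\in S'}}
P_y(w)\prod_{b\in S\setminus S'}r_{b,y_b}(z_b).
\]
Suppose that $|S'|\ge2as$. Then $w\in\mathcal L(y)$ for every $y$ in the sum, so $P_y(w)=h(w)$. The sum therefore equals
\[
h(w)\prod_{b\in S\setminus S'}\ \sum_{c\in E}r_{b,c}(z_b).
\]
By \eqref{eq:H}, this is zero unless $S'=S$. Since $|S|\ge2as$, the case $S'=S$ is included, and $\Psi_S$ is exactly the term \eqref{eq:term}.

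Suppose instead that $|S'|<2as$. For fixed $(\alpha,\beta)$, the expression $\Psi_{S'}$ is a polynomial in $\bar u$ with coefficients in $K$. Its degree is at most
\begin{align*}
\deg G+2as\sigma e+M\sigma(\mu-1)
&\le M\sigma\mu+(2a+1)s\sigma e\\
&\le\frac{\Delta}{2a}+(2a+1)\frac{\Delta}{2a^2}\ \le\ \frac{2\Delta}{a}.
\end{align*}
Here we used \eqref{eq:sigma} and $s\sigma e<s\Delta/M=\Delta/(2a^2)$. The coordinates of $\bar u$ lie in $E$, so $\pi$ acts only on the coefficients of this polynomial. Hence
\[
R_{\alpha,\beta}(u)=\sum_{|S'|<2as}\pi(\Psi_{S'})
\]
belongs to $\cP_{s,2\Delta/a}$. The term \eqref{eq:term} lies in $E$ and is fixed by $\pi$, so it equals $\pi(\Psi)+R_{\alpha,\beta}(u)$. This is the required identity.
\end{proof}

Next we turn this identity into a step of the decoder.

\begin{claim}\label{cl:compose}
Let $s,\Delta,W,W'$ be as in Claim~\ref{cl:step}. If $\cP_{s,2\Delta/a}$ is $(q,\ell)$-decodable, then $\cP_{s,\Delta}$ is $(q+2,\ \ell+mD+W+W')$-decodable.
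\end{claim}

\begin{proof}
Given $x$, generate $(p_1,\dots,p_q)$ using the map for $\cP_{s,2\Delta/a}$. Independently choose uniform $\alpha\in X$, $\beta\in\F_2^W$ and $\eta\in\F_2^{W'}$. Put $u=x+\alpha$ and $v=\beta+\varphi(u,\alpha)$. The new positions are
\[
(u,v,\eta),\qquad(u,v,\eta+\psi(\alpha)),\qquad(\alpha,\beta,p_1),\ \dots,\ (\alpha,\beta,p_q).
\]
The last $q$ positions are uniform by independence. The first two are uniform because $u$ is uniform and, given $\alpha$, the strings $\beta$ and $\eta$ are independent uniform pads.

Let $f\in\cP_{s,\Delta}$, and take $\Phi$ and $R_{\alpha,\beta}$ from Claim~\ref{cl:step}. The first two tables are both $\Phi$. By additivity, their entries sum to $\Phi(u,v,\psi(\alpha))$. For each $(\alpha,\beta)$, the function $x\mapsto R_{\alpha,\beta}(x+\alpha)$ lies in $\cP_{s,2\Delta/a}$ by translation invariance. Let $T_1^{\alpha,\beta},\dots,T_q^{\alpha,\beta}$ be its tables. The remaining tables are $(\alpha,\beta,p)\mapsto T_j^{\alpha,\beta}(p)$, and their entries sum to $R_{\alpha,\beta}(u)$. By \eqref{eq:step}, all $q+2$ entries sum to $f(x)$.
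\end{proof}

We can now finish the proof. Let $s<D$ be a power of $3$, and put $\Delta_i=s2^\mu(2/a)^i$. Let $i^*$ be the least $i\ge0$ with $\Delta_i\le4a^3\mu s$. Then
\[
i^*\le\lceil\mu/\log(a/2)\rceil=O(m/\log a).
\]
Suppose that $\cA_s$ is $(q,\ell)$-decodable. By Claim~\ref{cl:spaces}(ii), so is $\cP_{s,\Delta_{i^*}}$. Apply Claim~\ref{cl:compose} with $\Delta=\Delta_{i^*-1},\dots,\Delta_0$ in turn, and then use Claim~\ref{cl:spaces}(i). We find that $\cA_{3s}$ is decodable with parameters
\[
\Big(q+2i^*,\ \ \ell+i^*\cdot O(a^5m^4D^{3/2})\Big).
\]
Start from Claim~\ref{cl:base} and do this for $s=1,3,\dots,D/3$. There are $O(\log\log k)$ values of $s$. Recall that $m=O(\log\log k)$, $D<3\log k$ and $a\le\log k$. It follows that $\cA_D$ is $(q,\ell)$-decodable with
\[
q=m+1+O\!\left(\frac{(\log\log k)^2}{\log a}\right)=O\!\left(\frac{(\log\log k)^2}{\log a}\right),
\qquad
\ell=O\!\left(a^5(\log k)^{3/2}(\log\log k)^6\right).
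\]
The space $\cA_D$ contains all functions $X\to E$, so Claim~\ref{cl:code} gives a code of length $n=q2^\ell$. This proves Theorem~\ref{thm:main}.\qed

\section{Proof of Corollary \ref{cor:main}}

For (i), take $a=\lceil(\log k)^{\eps/6}\rceil$ in Theorem~\ref{thm:main}. For (iii), take $a=4$. The client sends $p_j$ to the $j$th server, which returns that bit of the codeword. Each server sees a uniform position, and the total communication is $q(\ell+1)$.

Part (ii) follows from (i) and the next claim. It is a simple form of the distance amplification of \cite{AEL95,KMRS17}, and we include a proof.

\begin{claim}\label{cl:noise}
Suppose there is a smooth strong $q$-query LDC of dimension $k$, with $q\ge2$ and blocks of size $2^\ell\ge72q$. Then there is a binary linear LDC of dimension $k$ and length $2^{2\ell+72q^2}$ that tolerates a $1/12$ fraction of errors, with success probability $2/3$, using $O(q\log q)$ queries.
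\end{claim}

\begin{proof}
View the blocks of a codeword as tables $T_1,\dots,T_q:\F_{2^\ell}\to\F_2$. Put $h=72q$, and fix distinct $c_1,\dots,c_h\in\F_{2^\ell}$. Call a pair $(\rho,\rho')\in\F_{2^\ell}^2$ a {\em line}, with points $\rho+c_i\rho'$ for $i\in[h]$. The new codeword has the bit
\[
\sum_{j\in[q],\,i\in[h]}\eta_{j,i}\,T_j(\rho+c_i\rho')
\]
at position $(\rho,\rho',\eta)$, for each line and each $\eta\in\F_2^{q\times h}$.

To read $T_j(p)$, choose $i$, $\rho'$ and $\eta$ uniformly, and put $\rho=p+c_i\rho'$. Add the bit at $(\rho,\rho',\eta)$ to the bit at the position obtained by flipping $\eta_{j,i}$. Let $\xi(\rho,\rho')\in[0,1]$ be the fraction of corrupted positions that belong to a given line, so that $\Ex[\xi]\le1/12$. Let $\bar\xi(p)$ be the mean of $\xi$ over the line chosen for $p$. The reading is wrong with probability at most $2\bar\xi(p)$.

Call $p$ {\em bad} if $\bar\xi(p)>1/6$, and let $\vartheta$ be the fraction of bad points. For a uniform line, let $V$ be the fraction of its $h$ points that are bad. These points are uniform and pairwise independent, so $V$ has mean $\vartheta$ and variance at most $\vartheta/h$. By the Cauchy--Schwarz inequality,
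\[
\frac\vartheta6\ \le\ \Ex_p\big[\mathbf 1[p\text{ is bad}]\,\bar\xi(p)\big]
=\Ex[\xi V]
=\vartheta\,\Ex[\xi]+\Ex[\xi(V-\vartheta)]
\ \le\ \frac{\vartheta}{12}+\sqrt{\frac{\vartheta}{12h}}.
\]
Hence $\vartheta\le12/h=1/(6q)$.

Run the original decoder, and replace each query by the majority of $O(\log q)$ independent readings. Each of its $q$ points is uniform, so with probability at least $5/6$ none is bad. At a point that is not bad, one reading errs with probability at most $1/3$, and the majority errs with probability at most $1/(6q)$. The total error probability is at most $1/3$.
\end{proof}

\end{document}
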